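\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\rO}{\mathrm{O}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Speh}{Speh}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
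\DeclareMathOperator{\den}{den}

\begin{document}

\title[Optimal equidistribution of genera]{Optimal equidistribution of genera via periods on $\GL_{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Large genera of positive definite lattices of rank $n\geq 3$ are known to equidistribute in the space of lattices, with a power saving of unspecified exponent. We determine the true exponent when $n$ is large compared with the number of generators of the discriminant group. For every such genus of determinant $D$, the discrepancy in $L^2$-Sobolev norm has exact order $D^{-1/4}$, and the set of lattices far from the genus has measure of exact order $D^{-1/2}$. The most non-tempered part of the spectrum is computed by the Siegel--Weil formula. The rest is bounded all at once, through a mean square over genera which is an $\rO(n,n)$-period on $\GL_{2n}$.
\end{abstract}

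\maketitle

\section{Introduction}

The distribution of integral quadratic forms of large determinant has been studied by automorphic methods in rank two \cite{Duke}, and by unipotent dynamics in higher rank, see for example \cite{EO}. For a single genus of rank at least three, Einsiedler, Margulis, Mohammadi and Venkatesh prove in \cite[Section 3]{EMMV} that equidistribution holds with a power saving. Their exponent, like that of the more general theorem of \cite{ELMW}, is not made explicit. As far as we know, the correct rate had not been found in any rank. In this paper we find it in all large ranks.

Let $\cY=\GL_n(\Z)\backslash \GL_n(\R)/\R^\times\rO(n)$ be the space of Euclidean lattices of rank $n$ up to similarity, with its invariant probability measure $\mu$ and its Laplacian $\Delta$. Let $\cG$ be a genus of positive definite integral lattices of rank $n$, even or odd. Its discriminant group $A_\cG=L^*/L$ and its determinant $D=|A_\cG|$ do not depend on $L\in\cG$. We put
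\[
P_\cG(f)=\sum_{L\in\cG}\frac{f(L)}{|\rO(L)|},\qquad m(\cG)=P_\cG(1),\qquad \mu_\cG(f)=\frac{P_\cG(f)}{m(\cG)}.
\]
We fix an integer $\ell$, large enough in terms of $n$, and set $S_p(f)=\|f\|_p+\|\Delta^\ell f\|_p$. The implied constants in the next two theorems depend only on $n$ and $\ell$.

\begin{theorem}\label{thm:L2}
Let $r\geq 1$ and $n\geq 10^4r$, and assume that $A_\cG$ is generated by $r$ elements. Then
\[
\sup_{0\neq f\in C_c^\infty(\cY)}\frac{|\mu_\cG(f)-\mu(f)|}{S_2(f)}\asymp D^{-1/4}.
\]
\end{theorem}

For instance, when $n\geq 10^4$ this applies to every genus of squarefree determinant.

\begin{remark}
The sublattices of prime index $p$ in $\Z^n$ have determinant $D=p^2$, and the corresponding averaging operator has norm $\asymp p^{-1/2}=D^{-1/4}$ on functions of mean zero \cite{COU}. So a genus has the same exponent as Hecke points, although in general it is not a Hecke translate of a fixed set.
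\end{remark}

For bounded test functions the exponent almost doubles.

\begin{theorem}\label{thm:Linf}
Under the same assumptions,
\[
D^{-1/2}\ll\sup_{0\neq f\in C_c^\infty(\cY)}\frac{|\mu_\cG(f)-\mu(f)|}{S_\infty(f)}\ll D^{-1/2+2r/n}.
\]
\end{theorem}

\begin{corollary}\label{cor:cover}
Under the same assumptions, for $\rho>0$, the set of points of $\cY$ at distance more than $\rho$ from all lattices of $\cG$ has measure $\asymp_{n,\rho}D^{-1/2}$.
\end{corollary}

The three lower bounds have the same cause. An integral lattice has no nonzero vector of length less than one, so $\cG$ misses a part of the cusp of measure $\asymp D^{-1/2}$. The upper bounds say that there is no larger obstruction.

\begin{remark}
The constant $10^4$ is wasteful, but our argument does not reach small ranks, nor discriminant groups with close to $n$ generators. The correct exponent remains open in those cases. Optimality refers to the norms $S_p$, and we make no such claim for a fixed function $f$.
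\end{remark}

Here is how the proof goes. We smooth $\mu_\cG$ into a function $\eta$, and split $\eta$ according to a spectral notion of rank, which in the range where we use it corresponds to that of Howe \cite{Howe}. The component $\eta_j$ of small rank $j$ is detected by theta series in $j$ vectors, so the Siegel--Weil formula applies to it. We obtain $\|\eta_j\|_2\ll D^{-j/4}$ in Proposition \ref{prop:low}. Siegel's formula has long been used to compare particular statistics of a genus with those of a random lattice, see \cite{vW} for a recent instance, but theta series in few vectors see only a thin part of the spectrum.

For the remaining part we pass to $\GL_{2n}$. Two lattices in one genus glue to the even unimodular lattice of signature $(n,n)$. As a result, the sum of $|\rO(A_\cG)|P_\cG(f)^2$ over all even genera of determinant about $X$ is the $\rO(n,n)$-period of a pseudo-Eisenstein series built from two copies of $f$. When $f$ has rank greater than $k$, decay of $2$-adic matrix coefficients saves $X^{k/20}$ in this period (Proposition \ref{prop:meansquare}). Dropping all genera but one costs a power of $X$ which depends on $r$ but not on $n$ or $k$, so we win by taking $k$ large (Corollary \ref{cor:high}).

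Several ingredients are borrowed. Bounding one term by a mean square goes back to Rankin \cite{Rankin}. Periods of Eisenstein series are unfolded along parabolic orbits in \cite{JLR}, and periods on $\GL_n$ are studied through Eisenstein series on $\GL_{2n}$ in \cite{MOY}. Convolution operators annihilating part of the Eisenstein spectrum come from \cite{LV}. The fact that only very degenerate Eisenstein series are very non-tempered is used for a counting problem in large rank in \cite{BL}.

\section{Notation}\label{sec:not}

We fix $r$, $n$ and $\cG$ as in Theorem \ref{thm:L2}, and set
\[
k=1000r\leq n/10,\qquad \lambda=D^{1/n}.
\]
We also fix an order of differentiability $s$, large in terms of $n$. Implied constants may depend on $n$ and on auxiliary functions fixed along the way, but never on $\cG$.

We write $G_N=\GL_N$ and $K_N=G_N(\widehat\Z)$. A superscript $1$ denotes the kernel of $|\det|$, and
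\[
[G_N]=G_N(\Q)\R_{>0}\backslash G_N(\A)=G_N(\Q)\backslash G_N(\A)^1,
\]
with its invariant probability measure $\mu$. Vectors are rows, so that $\cX_N=[G_N]/K_N$ is the space of lattices $\Z^Ng$ of covolume one, and $\cY=\cX_n/\rO(n)$. Norms in $C^s$ are defined by left invariant differential operators. We denote by $\psi=\psi_\infty\psi_f$ the standard character of $\A/\Q$. Adelic vector spaces carry their Tamagawa measures.

For $\Lambda\in\cX_N$, let $\alpha(\Lambda)$ be the inverse of the least covolume of a nonzero sublattice of $\Lambda$, of any rank. Note that $\alpha(\Lambda^*)=\alpha(\Lambda)$.

\begin{lemma}\label{lm:geom}
\begin{enumerate}
\item One has $\mu(\alpha>Y)\ll Y^{-N}$.
\item If $\Omega\subset G_N(\R)^1$ is compact and $F\geq 0$ is a function on $\cX_N$, then $\int_\Omega F(\Lambda g)\,dg\ll_\Omega\alpha(\Lambda)^{2N}\mu(F)$.
\item The number of primitive sublattices of $\Lambda$ of covolume at most $C$ is $\ll_C\alpha(\Lambda)^{2N}$.
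\end{enumerate}
\end{lemma}
\begin{proof}
By unfolding, the mean number of primitive sublattices of given rank $0<i<N$ and covolume at most $v$ is a constant times $v^N$. This gives (1).

For (2), write $\Lambda=\Z^Nx$ with $x$ in a Siegel set, and let $v_1\leq\dots\leq v_N$ be the successive minima. If $\gamma\in G_N(\Z)$ and $x^{-1}\gamma x$ is bounded, then $\gamma_{ab}\ll v_a/v_b$. So the fibres of $g\mapsto\Lambda g$ on $\Omega$ have size
\[
\ll\prod_{a>b}v_a/v_b\asymp\prod_i(v_1\cdots v_i)^{-2}\leq\alpha(\Lambda)^{2N}.
\]
Finally (3) follows from (2), applied to the number of primitive sublattices of covolume at most $2C$, with $\Omega$ a small neighbourhood of the identity.
\end{proof}

We use two classical mean value formulas. Let $\Phi\in C_c^\infty(\A^{j\times n})$, and set $\Theta_\Phi(g)=\sum_{x\in\Q^{j\times n}}\Phi(xg)$ for $g\in G_n(\A)^1$. If $j<n$, Rogers' formula \cite{Rogers,Schmidt} reads
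\begin{equation}\label{eq:rogers}
\mu(\Theta_\Phi)=\sum_{W\subseteq\Q^j}\int_{W\otimes\A^n}\Phi(x)\,dx,
\end{equation}
where $W$ runs over the subspaces of $\Q^j$. If $S$ is a positive definite rational matrix and $n>2j+2$, the Siegel--Weil formula \cite{Weil} reads
\begin{equation}\label{eq:SW}
\int_{\rO(S,\Q)\backslash\rO(S,\A)}\Theta_\Phi(h)\,dh=\sum_{W\subseteq\Q^j}\sum_R\int_{W\otimes\A^n}\Phi(x)\,\psi(\tr R\,xS\,{}^tx)\,dx.
\end{equation}
Here $dh$ has total mass one, and $R$ runs over the rational quadratic forms on $W$. Both series converge absolutely.

\section{The rank of an automorphic representation}\label{sec:rank}

By \cite{MW95}, \cite{MW89} and \cite{JS}, the space $L^2([G_N])$ is the multiplicity free direct integral of the irreducible representations
\[
\Pi=\Speh(\sigma_1,l_1)\times\dots\times\Speh(\sigma_q,l_q),
\]
realized by Eisenstein series, where the $\sigma_i$ are unitary cuspidal representations of general linear groups. If $\sigma$ is unramified at $2$, the Satake parameters at $2$ of $\Speh(\sigma,l)$ form the strings $(2^{(l+1)/2-i}y)_{1\leq i\leq l}$, where $y$ runs over those of $\sigma$. One has $|y|^{\pm1}<2^{1/2}$ by \cite{JS}, and $|y|=1$ if $\sigma$ is a character.

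\begin{definition}
The \emph{rank} of $\Pi$ is $N-\max_il_i$. We denote by $L^2_j$, resp.\ $L^2_{>j}$, the part of $L^2(\cY)$ of rank $j$, resp.\ of rank greater than $j$.
\end{definition}

If $\Pi$ has rank $j<N/2$, its longest block is a character of $G_{N-j}$. In particular $L_0^2$ consists of the constants. The ranks are separated by Hecke operators at the prime $2$.

\begin{lemma}\label{lm:Q}
Let $0\leq j\leq k$. The spherical Hecke algebra of $G_n(\Q_2)$ contains a real self-adjoint element $Q_j$, supported on $G_n(\Q_2)^1$ and nonnegative in every unitary representation, with the following properties.
\begin{enumerate}
\item It is bounded below by a positive constant on $L^2_{>j}$.
\item It kills the locally constant right $G_n(\Z_2)$-invariant functions on $\Q_2^{i\times n}$, for all $i\leq j$.
\item If $\Pi$ occurs in $L^2([G_{2n}])$ and has rank at most $j$, then $Q_j$, acting through the second factor, kills the Jacquet module of $\Pi_2$ relative to $G_n\times G_n$.
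\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal Z\subset(\C^\times)^n/\mathfrak S_n$ be the set of Satake parameters containing a string $z,2z,\dots,2^{n-j-1}z$. It is a closed subvariety, stable under scaling and complex conjugation. Let $T_1,\dots,T_c$ be real homogeneous generators of its ideal, viewed as Hecke operators, and set
\[
Q_j=\Big(\sum_iT_i^*T_i\Big)^n.
\]
On $L^2_{>j}$ all Satake parameters satisfy $|x|^{\pm1}\leq 2^{(n-j-2)/2}$. For a block built from a character this is because $l\leq n-j-1$, and for the other blocks it is because $l\leq n/2$. These inequalities define a compact set disjoint from $\mathcal Z$, which proves (1).

Each $T_i$ kills any representation parabolically induced from $\chi\otimes\tau$, where $\chi$ is a character of $G_a(\Q_2)$ with $a\geq n-j$ and $\tau$ is smooth. Indeed the Satake transform of $T_i$ vanishes identically once $a$ of its variables are specialized to a string. The smooth functions on the $i\times n$ matrices of rank $i$ form such a representation, and (2) follows by density.

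In (3), $\Pi_2$ is induced from a character of $G_{2n-i}(\Q_2)$ and a representation of $G_i(\Q_2)$, with $i\leq j$. By the geometric lemma \cite{BZ}, its Jacquet module has a filtration with at most $i+1\leq n$ steps, each of the above form as a representation of the second factor.
\end{proof}

For $c\geq 0$, let $K_0(2^c)\subseteq K_{2n}$ be the subgroup of matrices whose lower left $n\times n$ block is divisible by $2^c$. Let $e_K$ be the operator of averaging over $G_{2n}(\Z_2)$.

\begin{lemma}\label{lm:decay}
Let $e\geq0$, $X=2^{en}$, and $z=\diag(I_n,2^{e}I_n)\in G_{2n}(\Q_2)$. Let $\theta\in L^2([G_{2n}])$ be fixed by $K_0(2)$ and lie in the part of rank greater than $k$. Then
\[
\|e_K(z\cdot\theta)\|_2\ll X^{-k/5}\|\theta\|_2,
\]
where $z$ acts by right translation.
\end{lemma}
\begin{proof}
Put $N=2n$. It is enough to prove the bound uniformly for each $\Pi$ of rank greater than $k$ and unramified at $2$. Let $\nu_1\geq\dots\geq\nu_N$ be the numbers $\log_2|x|$, for $x$ a Satake parameter of $\Pi_2$. They fall into strings of lengths $l_i\leq N-k-1$. Each string is shifted from its centred position by less than $1/2$, and the $N$ shifts have sum zero.

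Suppose that $u_i$ of the $u$ largest exponents belong to the $i$-th string. By concavity of $t(1-t)$ one has $\sum_iu_i(l_i-u_i)\leq(\max_il_i)\,u(N-u)/N$. Therefore
\[
\nu_1+\dots+\nu_u\leq\frac12\sum_iu_i(l_i-u_i)+\frac12\min(u,N-u)\leq\Big(1-\frac{k-1}N\Big)\frac{u(N-u)}2 .
\]
Set $m=\lceil N/(k-1)\rceil$. We have shown that $\nu$ is dominated by $1-1/m$ times the half sum of the positive roots. Hence the spherical function of $\Pi_2$ lies in $L^{2m+\epsilon}$ modulo the centre. By \cite{CHH}, the matrix coefficients of unit vectors fixed by $K_0(2)$ are then $\ll\Xi^{1/m}$ uniformly in $\Pi$, where $\Xi$ is Harish-Chandra's function. It remains to note that $\Xi(z)\ll X^{-n/2+\epsilon}$ and that $n/(2m)>k/5$.
\end{proof}

\section{The smoothed genus}\label{sec:eta}

Fix a real, compactly supported, bi-$\rO(n)$-invariant function $\kappa$ of class $C^s$ on $G_n(\R)^1$, and write $(f*\kappa)(x)=\int f(xg)\kappa(g)\,dg$. We define the function $\eta$ on $\cY$ by
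\[
\mu(f\eta)=\mu_\cG(f*\kappa).
\]
We denote by $\eta_j$ and $\eta_{>k}$ its projections to $L^2_j$ and $L^2_{>k}$. Thus $\eta_0=\int\kappa$. We need one crude bound.

\begin{lemma}\label{lm:sup}
One has $\|\eta\|_\infty\ll D^{(n+1)/2}m(\cG)^{-1}\ll D^{2r}$.
\end{lemma}
\begin{proof}
Let $x\in G_n(\R)^1$ have reduced rows $x_a$, so that $\prod_a|x_a|\asymp1$. Then $m(\cG)|\eta(x)|$ is bounded by a constant times the number of Gram matrices $S$ of lattices of $\cG$ such that $\lambda^{-1}x^{-1}S\,{}^tx^{-1}$ lies in a fixed compact set. These satisfy $S_{ab}\ll\lambda|x_a||x_b|$. If there is at least one, then $\lambda|x_a|^2\gg S_{aa}\geq1$ for all $a$. So their number is
\[
\ll\prod_{a\leq b}\lambda|x_a||x_b|\asymp D^{(n+1)/2}.
\]

By the mass formula, $D^{(n+1)/2}m(\cG)^{-1}$ is a constant times the product of the local densities $\beta_p$, and $\beta_p=1+O(p^{-2})$ for $p\nmid 2D$. Let $p^{e_1}\geq\dots\geq p^{e_r}$ be the elementary divisors of the $p$-part of $A_\cG$. Then $\beta_p\ll p^{e_1+2e_2+\dots+re_r}$ by \cite[Theorem 5.6.3]{Kitaoka}. The product is therefore $\ll D^{r+\epsilon}$.
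\end{proof}

\section{A mean square over genera}\label{sec:high}

In the following statement $\rO(A_{\cG'})$ is the isometry group of the discriminant quadratic form, and no condition is imposed on $A_{\cG'}$.

\begin{proposition}\label{prop:meansquare}
Let $u$ be a real function of class $C^s$ on $\cY$, supported where $\alpha\leq Y$, and let $f=Q_ku$. For $X=2^{en}$ with $e\geq0$,
\[
\sum_{\cG'}|\rO(A_{\cG'})|\,P_{\cG'}(f)^2\ll X^{n-k/20}\,Y^{8n}\,\|u\|_{C^s}^2,
\]
the sum being over all even positive definite genera $\cG'$ of rank $n$ with $X\leq\det\cG'\leq2^nX$.
\end{proposition}
\begin{proof}
(1) We first define the pseudo-Eisenstein series. Let $H\subset G_{2n}(\R)$ be the orthogonal group of $J=\diag(-I_n,I_n)$, and let $P\subset G_{2n}$ be the group of block matrices $p=\left(\begin{smallmatrix}a&*\\0&d\end{smallmatrix}\right)$. The set $P(\R)H$ is open, since it consists of the matrices whose last $n$ rows span a positive definite subspace. Moreover $P(\R)\cap H=\rO(n)\times\rO(n)$.

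Fix $b\in C_c^\infty(H)$ of integral one and left invariant under $\rO(n)\times\rO(n)$. Fix also $w\in C_c^\infty(\R_{>0})$, nonnegative and at least $1$ on $[1,2^n]$. For $c\geq0$, let $\Psi_{X,c}$ be the function on $G_{2n}(\A)$ supported on $P(\A)HK_0(2^c)$ and given there by
\[
\Psi_{X,c}(phg)=f(d)\,f({}^ta^{-1})\,w\Big(\frac{|\det d|}{X|\det a|}\Big)\,b(h),\qquad h\in H,\ g\in K_0(2^c).
\]
It is of class $C^s$, as $b$ has compact support. We put
\[
\theta_{X,c}(x)=\sum_{\gamma\in P(\Q)\backslash G_{2n}(\Q)}\Psi_{X,c}(\gamma x).
\]
This is a locally finite sum, indexed by the primitive sublattices $M$ of rank $n$ of the lattice defined by $x$.

(2) We compute its period. Let $\Lambda_0\subset\R^{2n}$ be even and unimodular for $J$, and let $\Gamma\subset H$ be its isometry group. Only positive definite $M\subset\Lambda_0$ contribute to $\theta_{X,0}(\Lambda_0h)$.

For such an $M$, choose $h_M\in H$ moving $M$ into the span of the last $n$ coordinates, and write $\Lambda_0h_M=\Z^{2n}p$. Then $\Z^nd\simeq M$. The lattice $\Z^na$ is the projection of $\Lambda_0$ orthogonally to $M$, which is the dual of $M^\perp$. Hence $\Z^n\,{}^ta^{-1}$ is the lattice $M'$ obtained from $M^\perp$ by changing the sign of the form, and $|\det d/\det a|=\det M$. The term indexed by $M$ is thus $f(M)f(M')w(\det M/X)b(h_M^{-1}h)$, and
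\[
\int_{\Gamma\backslash H}\theta_{X,0}(\Lambda_0h)\,dh=\sum_{M\bmod\Gamma}\frac{f(M)f(M')}{|\Gamma_M|}\,w\Big(\frac{\det M}X\Big).
\]

The even unimodular lattice of signature $(n,n)$ is unique. So by \cite[Proposition 1.6.1]{Nikulin}, the groupoid of pairs $(\Lambda_0,M)$ is equivalent to that of triples $(M,M',\iota)$, where $M$ and $M'$ are even and positive definite of rank $n$, and $\iota$ is an isometry of their discriminant forms. Such an $\iota$ exists if and only if $M$ and $M'$ are in the same genus \cite[Corollary 1.9.4]{Nikulin}. Therefore
\begin{equation}\label{eq:period}
\int_{\Gamma\backslash H}\theta_{X,0}(\Lambda_0h)\,dh=\sum_{\cG'\text{ even}}|\rO(A_{\cG'})|\,P_{\cG'}(f)^2\,w\Big(\frac{\det\cG'}X\Big).
\end{equation}

(3) We express $\theta_{X,0}$ in terms of $\theta:=\theta_{1,1}$. For $c\geq1$, the $2$-adic component of $P(\A)K_0(2^c)$ is the set of products $p\left(\begin{smallmatrix}I&0\\y&I\end{smallmatrix}\right)$ with $y\equiv0\bmod2^c$. Let $z$ be as in Lemma \ref{lm:decay}. We have
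\[
p\begin{pmatrix}I&0\\2^ey&I\end{pmatrix}z=pz\begin{pmatrix}I&0\\y&I\end{pmatrix}.
\]
Replacing $p$ by $pz$ divides $|\det d|$ by $X$ and does not change $f(d)$. Hence $z\cdot\Psi_{1,1}=\Psi_{X,e+1}$. Summing over the cosets of $K_0(2^{e+1})$ gives
\begin{equation}\label{eq:translate}
\theta_{X,0}=[K_{2n}:K_0(2^{e+1})]\;e_K(z\cdot\theta),\qquad [K_{2n}:K_0(2^{e+1})]\asymp X^n.
\end{equation}

(4) The function $\theta$ is bounded. Suppose that $M\subset\Lambda$ contributes to it. Since $b$ and $w$ have compact support, $M$ and $\Lambda/M$ have covolume $\asymp1$, and both satisfy $\alpha\ll Y$. The covolume of a sublattice of $\Lambda$ is at least the product of those of its intersection with $M$ and of its image in $\Lambda/M$. Thus $\alpha(\Lambda)\ll Y^2$. In particular $\theta$ has compact support, and by Lemma \ref{lm:geom}(3) the sum defining it has $\ll Y^{8n}$ nonzero terms. For any left invariant differential operator $Z$ of order at most $s$, it follows that
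\[
\|Z\theta\|_\infty\ll E:=Y^{8n}\|u\|_{C^s}^2.
\]

(5) The function $\theta$ has rank greater than $k$. Let $\varphi$ be an Eisenstein series attached to some $\Pi$ of rank at most $k$, and let $\varphi_P$ be its constant term along $P$. We unfold $\langle\theta,\varphi\rangle$ and integrate first over the second factor of the Levi subgroup. The inner integrals have the form
\[
\int_{G_n(\Q)\backslash G_n(\A)^1}(Q_ku)(d)\,\overline{\varphi_P(\diag(I_n,d)x)}\,dd .
\]
They vanish by Lemma \ref{lm:Q}(3), because $Q_k$ is self-adjoint and the constant term factors through the Jacquet module of $\Pi_2$. So $\theta$, and hence each $Z\theta$, is orthogonal to the part of rank at most $k$.

(6) By Equation \eqref{eq:translate}, Steps (4) and (5), and Lemma \ref{lm:decay}, we have
\[
\|\theta_{X,0}\|_\infty\ll X^nE,\qquad\|Z\theta_{X,0}\|_2\ll X^{n-k/5}E.
\]
We apply Sobolev's inequality on a fixed ball of $G_{2n}(\R)^1$, and then Lemma \ref{lm:geom}(2). This gives
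\[
\theta_{X,0}(\Lambda)\ll X^nE\min\big(1,\alpha(\Lambda)^{2n}X^{-k/5}\big)\leq X^{n-k/20}E\,\alpha(\Lambda)^{n/2}.
\]

In view of \eqref{eq:period}, it remains to check that $\alpha(\Lambda_0h)^{n/2}$ is integrable on $\Gamma\backslash H$. On a Siegel set of $H$, with torus coordinates $t_1\gg\dots\gg t_n\gg1$, one has $\alpha\asymp t_1\cdots t_n$, and the Haar measure is $\prod_it_i^{2i-2n}\,dt_i/t_i$. The integral converges because the partial sums
\[
\sum_{i\leq q}(n/2+2i-2n)=q(q+1-3n/2)
\]
are negative for $1\leq q\leq n$.
\end{proof}

\begin{corollary}\label{cor:high}
One has $\|\eta_{>k}\|_2\ll D^{-1/2}$.
\end{corollary}
\begin{proof}
Define $Y$ by $Y^n=D^{5r}$, and set $\eta^Y=\eta\,\mathbf 1_{\alpha\leq Y}$ and $u=\eta^Y*\kappa$. By Lemmas \ref{lm:Q}(1), \ref{lm:geom}(1) and \ref{lm:sup},
\[
\|\eta_{>k}\|_2^2\ll\langle Q_k\eta,\eta\rangle=\langle Q_k\eta^Y,\eta\rangle+O(D^{4r}Y^{-n})=\mu_\cG(Q_ku)+O(D^{-r}).
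\]
The function $u$ is supported where $\alpha\ll Y$, and $\|u\|_{C^s}\ll D^{2r}$.

Multiplying all forms by $2$ turns $\cG$ into an even genus of determinant $2^nD$, without changing $P_\cG$. We keep only this genus in Proposition \ref{prop:meansquare}. Since $D^nm(\cG)^{-2}\ll D^{4r}$ by Lemma \ref{lm:sup}, we find
\[
\mu_\cG(Q_ku)^2\ll D^{4r}\cdot D^{-50r}\cdot D^{40r}\cdot D^{4r}=D^{-2r}.
\]
Hence $\|\eta_{>k}\|_2^2\ll D^{-r}$.
\end{proof}

\section{The components of small rank}\label{sec:low}

In this section $1\leq j\leq k$ and $Q=Q_{j-1}$. Let $\cH_j$ be the space of right $\rO(n)K_n$-invariant functions in $L^2(G_j(\Q)\backslash\A^{j\times n})$.

Call $x_f\in\widehat\Z^{j\times n}$ \emph{primitive} if it has rank $j$ modulo every prime. Almost every $x\in\A^{j\times n}$ can be moved by $G_j(\Q)$ so that $x_f$ is primitive. The positive definite matrix $T=x_\infty\,{}^tx_\infty$ is then well defined modulo $G_j(\Z)$. Writing $\cP_j$ for the cone of such matrices and $d^*T$ for a suitable invariant measure, this identifies
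\[
\cH_j=L^2\big(G_j(\Z)\backslash\cP_j,\ (\det T)^{n/2}\,d^*T\big).
\]

Let $\cS_j$ be the space of right $\rO(n)K_n$-invariant $\Phi\in C_c^\infty(\A^{j\times n})$ supported where $x_\infty$ has rank $j$. For $\Phi\in\cS_j$ we set $\Phi^\flat(x)=\sum_{\gamma\in G_j(\Q)}\Phi(\gamma x)$. These functions lie in $\cH_j$, by the absolute convergence of \eqref{eq:rogers} in $2j$ vectors, and they are dense in it.

\begin{lemma}\label{lm:iso}
There is a Hecke equivariant unitary isomorphism $\mathcal E_j:\cH_j\to L^2_j$ such that $\mathcal E_j(\Phi^\flat)=\Theta_\Phi$ for all $\Phi\in Q\cS_j$.
\end{lemma}
\begin{proof}
The orbit of $(0,I_j)$ under $G_n(\A)^1$ has full measure in $\A^{j\times n}$. Hence $L^2(G_j(\Q)\backslash\A^{j\times n})$ is unitarily induced from the trivial character of $G_{n-j}$ and from $L^2(G_j(\Q)\backslash G_j(\A))$. By the spectral decomposition of Section \ref{sec:rank}, $\cH_j$ and $L^2_j$ are isomorphic as unitary modules over the spherical Hecke algebra of $G_n(\A)^1$. In particular $Q$ is invertible on $\cH_j$, and $(Q\cS_j)^\flat$ is dense.

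Let $\Phi\in Q\cS_j$. It vanishes on $W\otimes\A^n$ for any proper subspace $W$ of $\Q^j$. If $W\neq0$, its integrals along the cosets of $W\otimes\A^n$ vanish as well, by Lemma \ref{lm:Q}(2). Now apply \eqref{eq:rogers} to $\Phi\otimes\overline\Phi$. By these two facts, the only subspaces of $\Q^j\oplus\Q^j$ which contribute are the graphs of the elements of $G_j(\Q)$. So
\[
\|\Theta_\Phi\|_2^2=\sum_{\gamma\in G_j(\Q)}\int\Phi(x)\overline{\Phi(\gamma x)}\,dx=\|\Phi^\flat\|_2^2 .
\]
We obtain an equivariant isometry from $\cH_j$ into $L^2(\cY)$. Its image is isomorphic to $L^2_j$, hence equal to it, because $L^2(\cY)$ is multiplicity free.
\end{proof}

Let $S$ be the Gram matrix of a lattice of $\cG$. For $R\in\Sym_j(\Q)$ and $x\in\A^{j\times n}$ we put
\[
\xi_R(x)=\int_{K_n}\psi_f\big(\tr R\,x_fg\,S\,{}^t(x_fg)\big)\,dg\ \int_{G_n(\R)^1}\psi_\infty\big(\lambda\tr R\,x_\infty g^{-1}\,{}^t(x_\infty g^{-1})\big)\kappa(g)\,dg.
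\]
When $x_f$ is primitive, the first factor is a Gauss sum $\mathfrak g(R)$, which depends only on $R$ modulo $\Sym_j(\Z)$.

The second factor is $\widehat\omega(\lambda T^{1/2}RT^{1/2})$, where $\omega$ is the image of $\kappa(g)\,dg$ under the map sending $g$ to the lower right $j\times j$ block of $g^{-1}\,{}^tg^{-1}$. This map is a submersion. So $\omega$ has a density of class $C^s$ with compact support in $\cP_j$, and $\widehat\omega(R)\ll(1+\|R\|)^{-s}$.

Let $\den(R)$ be the index of $\{y\in\Z^j:Ry\in\Z^j\}$ in $\Z^j$. It is the least common denominator of the minors of $R$. Hence $\den(R)|\det R|\geq1$ if $R$ is invertible, and
\begin{equation}\label{eq:den}
\den(R)\leq(\det\gamma)^2\den({}^t\gamma R\gamma)
\end{equation}
for any nonsingular integral matrix $\gamma$. We also recall that the Siegel series $\sum_{R\bmod\Sym_j(\Z)}\den(R)^{-t}$ converges for $t>j+1$.

\begin{lemma}\label{lm:gauss}
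With $j'=\max(j,r)$, one has $\mathfrak g(R)\ll_\epsilon\den(R)^{-(n-j')/2+\epsilon}$. In particular $\mathfrak g(R)\ll\den(R)^{-n/3-j-2}$.
\end{lemma}
\begin{proof}
The sum $\mathfrak g(R)$ is a product of local averages of modulus at most one. Fix a prime $p$, and let $\delta$ be the $p$-part of $\den(2R)$.

Consider first the average of $\psi_p(\tr R\,xS\,{}^tx)$ over all $x\in\Z_p^{j\times n}$. Its squared modulus is at most the measure of the set of $y\in\Z_p^{j\times n}$ with $2RyS$ integral. At least $n-r$ elementary divisors of $S$ are units, so this measure is at most $\delta^{-(n-r)}$.

We now detect primitive $x$ by M\"obius inversion over the subspaces $U\subseteq\mathbb F_p^j$ with $Ux\equiv0$. The subspaces of dimension $i$ have total absolute M\"obius weight at most $p^{ij}$. For each of them the condition means that $x=\gamma x'$ with $x'$ integral, where $\gamma$ is a fixed integral matrix of determinant $p^i$. By \eqref{eq:den}, their contribution is at most
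\[
p^{ij-in}\min(1,p^{2i}/\delta)^{(n-r)/2}\leq p^{ij-in}(p^{2i}/\delta)^{(n-j')/2}\leq\delta^{-(n-j')/2}.
\]
The primitive matrices have measure at least $1/2$. So the local factor is at most $2(j+1)\delta^{-(n-j')/2}$, and the first claim follows from the divisor bound. The second holds because $j'\leq n/10$.
\end{proof}

We set $\Sigma=\sum_R\xi_R$ and $\Sigma^*=\sum_{\det R\neq0}\xi_R$. These functions are left $G_j(\Q)$-invariant, so we view them as functions of $T$:
\[
\Sigma(T)=\sum_{R\in\Sym_j(\Q)}\mathfrak g(R)\,\widehat\omega(\lambda T^{1/2}RT^{1/2}).
\]
We write $\min T$ for the minimum of $T$ on $\Z^j-\{0\}$.

\begin{lemma}\label{lm:sigma}
\begin{enumerate}
\item There is $c_0>0$ such that $\Sigma(T)=0$ whenever $\lambda\min T<c_0$.
\item If $c>0$ and $\lambda\min T\geq c$, then $\Sigma^*(T)\ll_c\det(\lambda T)^{-n/3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Apply Poisson summation on each coset of $\Sym_j(\Z)$. The dual sum is over the half-integral matrices of the form $\lambda T^{1/2}BT^{1/2}$, with $B$ in the support of $\omega$. Such a matrix is positive definite, so its minimum is at least $1$. Its minimum is also $\ll\lambda\min T$. For small $c_0$ the dual sum is therefore empty.

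(2) We may assume that $T$ is Minkowski reduced. The eigenvalues of $\lambda T$ are then $\gg1$, so $R_T=\lambda T^{1/2}RT^{1/2}$ satisfies $\|R_T\|\gg\|R\|$. For invertible $R$ we have
\[
\den(R)^{-1}\leq|\det R|\ll\|R_T\|^j\det(\lambda T)^{-1}.
\]
Lemma \ref{lm:gauss} now gives
\[
\Sigma^*(T)\ll\det(\lambda T)^{-n/3}\sum_R\den(R)^{-j-2}(1+\|R\|)^{jn/3-s},
\]
and the last series converges since $s$ is large.
\end{proof}

The first estimate concerns $\Sigma$ and the second concerns $\Sigma^*$. The operator $Q$ allows us to use both together.

\begin{proposition}\label{prop:low}
One has $\mathcal E_j^{-1}(Q\eta_j)=Q\Sigma=Q\Sigma^*$, and $\|\eta_j\|_2\ll D^{-j/4}$.
\end{proposition}
\begin{proof}
We first check that $\sum_R\int|\Phi\,\xi_R|$ is finite for $\Phi\in\cS_j$. After scaling by a rational number, we may assume that $x_f$ is integral on the support of $\Phi$. Write $x_f=\gamma x_f'$, with $x_f'$ primitive and $\gamma$ a nonsingular integral matrix modulo $G_j(\Z)$. The set of $x_f$ belonging to $\gamma$ has measure at most $|\det\gamma|^{-n}$. On it, the first factor of $\xi_R$ is
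\[
\mathfrak g({}^t\gamma R\gamma)\ll|\det\gamma|^{2j+4}\den(R)^{-j-2}.
\]
The sums over $\gamma$ and $R$ converge, since $n>3j+4$.

Choose $g_S\in G_n(\R)^1$ with $\lambda g_S\,{}^tg_S=S$. The measure $\mu_\cG$ is the image of the invariant probability measure of $\rO(S,\Q)\backslash\rO(S,\A)$ under $h\mapsto hg_S$. We apply \eqref{eq:SW} to $x\mapsto\int\Phi(xg_Sg)\kappa(g)\,dg$. Only $W=\Q^j$ contributes, and we get
\[
\mu(\eta\,\Theta_\Phi)=\int_{\A^{j\times n}}\Phi\,\Sigma,\qquad\Phi\in\cS_j.
\]
Replacing $\Phi$ by $Q\Phi$ and using Lemma \ref{lm:iso}, we see that $\mathcal E_j^{-1}(Q\eta_j)$ and $Q\Sigma$ have the same integral against every $\Phi\in\cS_j$. They are therefore equal.

If $R$ has rank $i<j$, the $2$-adic factor of $\xi_R$ depends only on $i$ linear combinations of the rows of $x$. So $Q\xi_R=0$ by Lemma \ref{lm:Q}(2), and $Q\Sigma=Q\Sigma^*$.

As $Q$ has compact support, $(QF)(T)$ is a bounded linear combination of values $F(\gamma T\,{}^t\gamma)$, with $\gamma$ in a fixed finite subset of $G_j(\Q)$. These matrices have minimum and determinant comparable to those of $T$. By Lemma \ref{lm:sigma}(1), $Q\Sigma$ is supported where $\lambda\min T\gg1$, and there $\det(\lambda T)\gg1$. By Lemma \ref{lm:sigma}(2), $Q\Sigma^*\ll\det(\lambda T)^{-n/3}$ on this set. Since the matrices of determinant one have finite volume modulo $G_j(\Z)$, we conclude that
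\[
\|\eta_j\|_2^2\ll\|Q\eta_j\|_2^2\ll\int_{\lambda^jt\gg1}(\lambda^jt)^{-2n/3}\,t^{n/2}\,\frac{dt}t\ll\lambda^{-jn/2}=D^{-j/2}.\qedhere
\]
\end{proof}

In rank one we also need an $L^1$ bound.

\begin{corollary}\label{cor:rankone}
One has $\|\eta_1\|_1\ll D^{-1/2+2r/n}$.
\end{corollary}
\begin{proof}
Take $j=1$ and put $\beta=(n-r-3)/2$. For $\lambda T\geq c_0$, Lemma \ref{lm:gauss} gives
\[
\Sigma^*(T)\ll\sum_{q\geq1}q^{-(n-r)/2+1/4}\sum_{a\neq0}\Big(1+\frac{\lambda T|a|}q\Big)^{-s}\ll(\lambda T)^{-\beta}.
\]
For $\lambda T<c_0$ we have $\Sigma^*(T)=-\int\kappa$, by Lemma \ref{lm:sigma}(1). Thus $\Sigma^*\ll\min(1,(\lambda T)^{-\beta})$, and $\Sigma^*\in\cH_1$. As $Q$ is invertible on $\cH_1$, Proposition \ref{prop:low} shows that $\eta_1=\mathcal E_1\Sigma^*$.

For integrable $F\in\cH_1$, put $\widetilde F(\Lambda)=\sum F(|v|^2)$, the sum being over the pairs $\pm v$ of primitive vectors of $\Lambda$. By the formulas of Siegel and Rogers \cite{Rogers}, $\widetilde F$ has mean $\int F$ and variance $\|F\|_2^2$. The isometry $F\mapsto\widetilde F-\int F$ agrees with $\mathcal E_1$ on $(Q\cS_1)^\flat$, hence everywhere. It follows that $\|\mathcal E_1F\|_1\leq2\|F\|_1$. Since $n/4<\beta<n/2$, we obtain
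\[
\|\eta_1\|_1\leq2\|\Sigma^*\mathbf 1_{T\leq1}\|_1+\|\Sigma^*\mathbf 1_{T>1}\|_2\ll\lambda^{-\beta}\leq D^{-1/2+2r/n}.\qedhere
\]
\end{proof}

\section{Proof of the main theorems}

\subsection{The upper bounds}

Corollary \ref{cor:high}, Proposition \ref{prop:low} and Corollary \ref{cor:rankone} show that, for any $\kappa$ as in Section \ref{sec:eta},
\begin{equation}\label{eq:final}
\|\eta-\eta_0\|_2\ll D^{-1/4},\qquad\|\eta-\eta_0\|_1\ll D^{-1/2+2r/n}.
\end{equation}

Take a radial local fundamental solution of $\Delta^\ell$ on $G_n(\R)^1/\rO(n)$, and cut it off smoothly. For large $\ell$ this produces two kernels $\kappa',\kappa''$ as in Section \ref{sec:eta} such that
\[
f=(\Delta^\ell f)*\kappa'+f*\kappa''
\]
for all $f\in C_c^\infty(\cY)$. If $\eta'$ and $\eta''$ are the corresponding functions, then
\[
\mu_\cG(f)-\mu(f)=\mu\big((\eta'-\eta_0')\Delta^\ell f\big)+\mu\big((\eta''-\eta_0'')f\big).
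\]
The upper bounds in Theorems \ref{thm:L2} and \ref{thm:Linf} follow from \eqref{eq:final} and H\"older's inequality.

For Corollary \ref{cor:cover}, take $\kappa$ of integral one and supported in the ball of radius $\rho$. Then $\eta-\eta_0=-1$ on the set in question, whose measure is therefore at most $\|\eta-\eta_0\|_2^2\ll D^{-1/2}$.

\subsection{The lower bounds}

Once scaled to covolume one, the lattices of $\cG$ have no nonzero vector shorter than $D^{-1/(2n)}$. For small $c>0$, let $U\subset\cY$ be the set of lattices with a nonzero vector shorter than $cD^{-1/(2n)}$. The first and second moments of the number of such primitive vectors, recalled in the proof of Corollary \ref{cor:rankone}, show that $\mu(U)\asymp_cD^{-1/2}$. If $c$ is small in terms of $\rho$, the set $U$ lies at distance more than $\rho$ from $\cG$. This completes the proof of Corollary \ref{cor:cover}.

Finally take $\rho=1$. Let $u$ be the characteristic function of a compact subset of $U$ of measure at least $\mu(U)/2$. Let $\kappa$ be smooth, of integral one and supported in the unit ball, and put $f=u*\kappa$. Then
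\[
\mu_\cG(f)=0,\qquad\mu(f)\asymp D^{-1/2},\qquad S_2(f)\ll D^{-1/4},\qquad S_\infty(f)\ll1.
\]
This gives the lower bounds in Theorems \ref{thm:L2} and \ref{thm:Linf}. \qed

\end{document}
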